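# Near-optimal online matching on the line with constant amortized recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ε > 0 we give a deterministic (1+ε)-competitive algorithm for online minimum-cost matching on the line whose amortized number of reassignments is poly(1/ε), independent of the number n of requests. Previously, every known constant-competitive algorithm had a recourse bound growing with n; the best was O(√log n). Our result proves a conjecture of Gupta, Krishnaswamy and Sandeep. We also show that amortization is necessary: with a worst-case budget per arrival, a constant ratio requires a budget of n^{Ω(1)}.

## 1. Introduction

A finite multiset $S\subset\mathbb R$ of servers is given. Requests $r_1,r_2,\dots\in\mathbb R$ arrive one at a time, at most $|S|$ in total. After arrival $t$, the algorithm must hold a matching $M_t$ of $r_1,\dots,r_t$ to distinct servers. Its cost is the total distance between matched pairs, and $\mathrm{OPT}_t$ denotes the minimum possible cost. Each change of the server of an earlier request is one *reassignment*. The *amortized recourse* is at most $\beta$ if, for every $t$, the first $t$ arrivals cause at most $\beta t$ reassignments.

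**Previous results.** Without recourse, Raghvendra [7] achieves ratio $O(\log n)$, and Peserico and Scquizzato [6] prove a lower bound of $\Omega(\sqrt{\log n})$. With recourse, the bounds for general instances on the line are as follows.

| Source | Ratio | Amortized recourse |
|---|---|---|
| Megow and Nölke [5] | $O(1)$ | $O(\log n)$ |
| Gupta, Krishnaswamy and Sandeep [2] | $3$ | $O(\log n)$ |
| [1], as reported in [4] | $1+\varepsilon$ | $O(\varepsilon^{-4}\log n)$ |
| Harada [4] | $3+\varepsilon$ | $O(\varepsilon^{-3}\sqrt{\log n})$ |
| **This paper** | $1+\varepsilon$ | $O(\varepsilon^{-12}\log(2/\varepsilon))$ |

Megow and Nölke obtain constant recourse for the special case of alternating instances. They ask whether constant ratio and constant recourse are possible in general, and [2] conjectures that they are.

**Theorem 1.** For every $\varepsilon\in(0,1]$ there is a deterministic online algorithm with amortized recourse $O(\varepsilon^{-12}\log(2/\varepsilon))$ such that $\mathrm{cost}(M_t)\le(1+\varepsilon)\mathrm{OPT}_t$ for all $t$.

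For fixed $\varepsilon$, this improves both the ratio and the recourse of [2, 4, 5], and removes the factor $\log n$ from [1]. We have not optimized the exponent 12, and we make no claim about running time.

Both [2] and [5] also ask about non-amortized recourse. The next theorem rules out a constant ratio with a polylogarithmic budget per arrival. It also shows that polynomial dependence on $1/\varepsilon$ is unavoidable.

**Theorem 2.**

(a) Suppose an algorithm, possibly randomized, makes at most $k$ reassignments per arrival. Its competitive ratio on instances with at most $n$ servers is at least $\frac1{12}\sqrt{\lfloor\log n/\log(32k+16)\rfloor}$.

(b) For $\varepsilon\le1/6$, maintaining ratio $1+\varepsilon$ requires amortized recourse $\Omega(1/\varepsilon)$.

**Approach.** Section 3 constructs a nearly optimal fractional flow whose regularizer adapts to the largest flow seen so far at each point. This flow makes few large moves in $L^1$ and sends little mass over long distances. Section 4 transfers both properties to an integer flow by lazy rounding. Section 5 stores that flow on a hierarchy of grids. Level $k$ undergoes total change $O_\varepsilon(8^k)$ but has cells of length proportional to $16^k$, so the recourse is a convergent series.

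The freezing of cheap edges follows an idea of [5]. The fractional rule resembles the harmonic rule of Gupta and Lewi [3], and our potential plays the role of the dual weights in [7]. Threshold rounding and the covering argument in Lemma 6 are standard techniques. The instance for Theorem 2(a) is a variant of that in [6]. All proofs are self-contained.

**Notation.** We write $\|\cdot\|$ for the $L^1(\mathbb R)$ norm and $|I|$ for Lebesgue measure. For a sequence of functions, $\Delta g_t=g_t-g_{t-1}$, and $\operatorname{osc}_{[s,t]}g=\max_{s\le u\le t}g_u-\min_{s\le u\le t}g_u$ pointwise. Step functions are right-continuous. Constants in $O(\cdot)$ are absolute.

## 2. Two reductions

### 2.1 Known size and scale

Most of the paper proves the following statement.

**Proposition 3.** Given $\eta\in(0,1]$, $B>0$ and $N\in\mathbb N$, there is a deterministic online algorithm with this guarantee. On every sequence of $T\le N$ requests with $\mathrm{OPT}_T\le B$, it maintains cost at most $\mathrm{OPT}_t+\eta B$ using $O(\eta^{-12}N)$ reassignments in total.

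*Proof of Theorem 1 from Proposition 3.* Suppose a matching $A$ of some requests of a set $R$ is fixed. The other requests can then be matched to the remaining servers at cost at most
$$\mathrm{OPT}(R)+\mathrm{cost}(A).\tag{1}$$
To see this, shortcut the alternating paths formed by $A$ and an optimal matching of $R$.

While $\mathrm{OPT}_t=0$, match each request at cost zero and give it class $-\infty$. Afterwards, give $r_t$ the class $\lceil\log_4\mathrm{OPT}_t\rceil$, which is nondecreasing in $t$.

Define a matching $A_c$ of the requests of class at most $c$ as follows. Start from the zero-cost matching, and match each successive class optimally to the servers not yet used. By (1), $\mathrm{cost}(A_c)\le4^c+2\,\mathrm{cost}(A_{c-1})$. By induction, $\mathrm{cost}(A_c)\le2\cdot4^c$.

Let $L=\lceil\log_4(32/\varepsilon)\rceil$. *Phase $c$* is the period in which requests of class $c$ arrive. During it, requests of class at most $c-L$ are frozen as in $A_{c-L}$, and the others are *live*.

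Serve the live requests from the remaining servers by Proposition 3. Use $\eta=\varepsilon/16$ and $B=2\cdot4^c$, which is a valid bound by (1). Let $N$ be the least power of two that is at least the number of live requests. Whenever $c$ or $N$ changes, restart by replaying the live requests internally. By (1), the total cost is at most
$$\mathrm{OPT}_t+4\cdot4^{c-L}+\eta B\le\mathrm{OPT}_t+\varepsilon4^{c-1}\le(1+\varepsilon)\mathrm{OPT}_t .$$

Each run, including its restart, costs $O(\varepsilon^{-12}N)$ reassignments. The values of $N$ in a phase sum to at most four times its number of live requests. Each request is live in at most $L$ phases and is frozen at most once. The recourse bound follows. ∎

### 2.2 From arcs to matchings

The *arc* with tail $x$ and head $y$ is the function $[x\to y]=\mathbf 1_{[x,\infty)}-\mathbf 1_{[y,\infty)}$. Its length is $|x-y|$. A *representation* of a function is a finite multiset of arcs summing to it, and its length is their total length. A *change* inserts or deletes one arc.

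A function $f_t$ is a *feasible flow* at time $t$ if
$$f_t=\sum_{i\le t}\mathbf 1_{[r_i,\infty)}-\sum_{v\in S_t}\mathbf 1_{[v,\infty)}$$
for some $t$-element submultiset $S_t\subseteq S$.

**Lemma 4.** Suppose we maintain representations of feasible flows $f_t$ online. Then we can maintain matchings whose cost is at most the length of the current representation, with at most two reassignments per change.

*Proof.* Use servers at the same location in a fixed order, so that $f_t$ determines $S_t$. Comparing jumps shows that at each location
$$\#\text{requests}+\#\text{heads}=\#\text{servers of }S_t+\#\text{tails}.$$
At each location, pair the objects on the left with those on the right. Keep each pair as long as both its members exist.

Following pairs and arcs from a request leads to a server. These walks are arc-disjoint and end at distinct servers, so they define a matching with the stated cost.

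A request is reassigned only if its old walk loses an arc or its server leaves $S_t$. By the displayed identity, the number of servers that leave is at most the number of changes. ∎

## 3. A stable fractional flow

Scale distances so that $B=1$. Fix an integer $q\ge150$ and let $\gamma=1/(2q)$. We will achieve additive error $O(\gamma)$ with $O(\gamma^{-12}N)$ reassignments, which implies Proposition 3.

### 3.1 Definition

Let $X=[x_L,x_R)$, where $x_L=\min S-10$ and $x_R=\max S+10$. Every request is within distance 1 of $S$.

A *site* is a server location or one of the two *sentinels* $x_L,x_R$. The capacity of a server location is its number of servers. Sentinels have infinite capacity. Step $t$ distributes one unit of mass $\mu_t$ over the sites. A site is *open* at time $t$ if the mass it received in steps $1,\dots,t$ is below its capacity. A *gap* of time $t$ is an interval $[v,v')$ between consecutive open sites. Over time, gaps can only merge.

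Let $\operatorname{clip}(a)=\max(-1,\min(1,a))$ and
$$P(a)=(1-\gamma)\operatorname{clip}(a/\gamma)+\gamma\operatorname{clip}(a).$$
On $[-1,1]$, the function $P$ is odd, has slope at least $\gamma$, and satisfies $|a|\le|P(a)|\le1$.

Starting from $g_0=0$ and $\sigma_0=1/|X|$, define on $X$
$$\Delta g_t=\sum_v\mu_t(v)[r_t\to v],\qquad \sigma_t=\max(\sigma_{t-1},|g_t|),\qquad a_t=g_t/\sigma_t,\qquad p_t=P(a_t).$$
Extend these functions by zero outside $X$. Define the potential $\varphi_t(x)=\int_x^{x_R}p_t$. Note that $a_t=\operatorname{clip}(g_t/\sigma_{t-1})$ and $p_t=P(g_t/\sigma_{t-1})$. Hence $\Delta a_t$ and $\Delta p_t$ are, at each point, zero or of the same sign as $\Delta g_t$.

**Choice of $\mu_t$.** For $\rho\in[0,1]$, send mass $\rho$ to the sites $v\ge r_t$ and mass $1-\rho$ to the sites $v<r_t$. On each side, fill the sites to capacity in order of distance. Choose the least $\rho$ for which $\int p_t=0$.

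Such a $\rho$ exists. Inductively $\int p_{t-1}=0$, so $\int p_t$ is nonpositive for $\rho=0$ and nonnegative for $\rho=1$. It is also continuous in $\rho$.

The *heads* of step $t$ are the sites with $\mu_t(v)>0$. Its *span* is the convex hull of $r_t$ and its heads. After the step, no site in the interior of the span is open.

**Lemma 5.**

1. The function $\varphi_t$ is 1-Lipschitz, nonnegative and nondecreasing in $t$. It vanishes at every site open at time $t$.
2. For $s\le t$, the function $g_t-g_s$ is nondecreasing on each gap of time $s$, and $\int p_s(g_t-g_s)\ge0$.
3. The function $g_t \bmod 1$ is constant on each gap of time $t$.
4. We have $\int p_tg_t\le\mathrm{OPT}_t$ and $|g_t|(1-|p_t|)\le\gamma\sigma_t$.

*Proof.* (1) The Lipschitz bound follows from $|p_t|\le1$. The function $\Delta p_t$ is nonpositive left of $r_t$, nonnegative right of $r_t$, supported in the span, and has integral zero. So $\Delta\varphi_t\ge0$, and $\Delta\varphi_t$ vanishes outside the interior of the span. Also $\varphi_0=0$.

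(2) The difference is a positive combination of arcs whose heads are open at time $s$. It can jump down only at such heads. For each such arc, $\int p_s\,[r\to v]=\varphi_s(r)-\varphi_s(v)=\varphi_s(r)\ge0$.

(3) Every site inside a gap has received an integer mass.

(4) Since $\varphi_t$ vanishes at open sites,
$$\int p_tg_t=\sum_{i\le t}\varphi_t(r_i)-\sum_{v\in S}\varphi_t(v).$$
As $\varphi_t$ is nonnegative and 1-Lipschitz, this is at most the cost of any matching. Finally, at each point either $|g_t|\le\gamma\sigma_t$ or $|p_t|\ge1-\gamma$. ∎

We will repeatedly use the identity
$$g_t-g_s=\sigma_t(a_t-a_s)+a_s(\sigma_t-\sigma_s).\tag{2}$$

### 3.2 A maximal inequality

The next lemma bounds the flow throughout a time interval in terms of its two endpoints.

**Lemma 6.** For $s\le t$, put
$$w=|g_t-g_s|+|a_s|(\sigma_t-\sigma_s),\qquad Z=\max_{s\le u\le t}|g_t-g_u|.$$
For every $K>0$,
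$$\|Z\|\le\frac4K\|\sigma_t\|+\Big(4+\frac{8K}\kappa\Big)\|w\|$$
holds with $\kappa=\gamma$. If $s=0$, it also holds with $\kappa=1$.

*Proof.* In both cases $|p_u-p_s|\ge\kappa|a_u-a_s|$. Fix $\lambda>0$, and let $W=\{w>\lambda\}$ and $H=\{\sigma_t>K\lambda\}$.

Take $u\in[s,t]$ and a gap $[v,v')$ of time $u$. By Lemma 5(2), the part of this gap where $g_t-g_u>2\lambda$ is a possibly empty interval $I=[x,v')$. By Lemma 5(1),
$$\int_I(p_u-p_s)=\varphi_u(x)-\varphi_s(x)\ge0 .$$
On $I\setminus W$, identity (2) gives $\sigma_u(a_u-a_s)\le g_u-g_t+w<-\lambda$. Thus $p_u-p_s$ is negative on $I\setminus W$ and at most $-\kappa/K$ on $I\setminus(W\cup H)$. It is at most 2 everywhere. Therefore $(\kappa/K)\,|I\setminus(W\cup H)|\le2|I\cap W|$, and so
$$|I|\le|I\cap H|+(1+2K/\kappa)\,|I\cap W|.$$
By symmetry, the same holds for the initial part of the gap where $g_t-g_u<-2\lambda$.

These finitely many intervals cover $\{Z>2\lambda\}$. In a minimal subcover, each point lies in at most two intervals. Hence
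$$|\{Z>2\lambda\}|\le2\,|\{\sigma_t>K\lambda\}|+2(1+2K/\kappa)\,|\{w>\lambda\}|.$$
Integrating over $\lambda>0$ proves the claim. ∎

**Lemma 7.** For all $t$, $\|\sigma_t\|\le300$ and $\|g_t\|\le2$.

*Proof.* Apply Lemma 6 with $s=0$, $\kappa=1$ and $K=8$. Here $w=|g_t|$ and $\sigma_t\le\sigma_0+|g_t|+Z$, so $\|\sigma_t\|\le2+138\|g_t\|$. Since $p_tg_t=|p_t||g_t|$, Lemma 5(4) gives $\|g_t\|\le1+\gamma\|\sigma_t\|$. Both claims follow from $\gamma\le1/300$. ∎

### 3.3 Few large moves

**Lemma 8.** For any times $t_0<\dots<t_m$,
$$\sum_{i=1}^m\big\|\operatorname{osc}_{[t_{i-1},t_i]}g\big\|=O\big((m/\gamma)^{3/4}\big).$$

*Proof.* Let $\Psi(a)=\int_0^aP$, which lies in $[0,1]$ for $|a|\le1$. Define the energy
$$V_t=\int\sigma_t\big(2+\Psi(a_t)\big)\in[0,900].$$
For $s\le t$, the slope bound on $P$ gives
$$\Psi(a_t)\ge\Psi(a_s)+p_s(a_t-a_s)+\tfrac\gamma2(a_t-a_s)^2.$$
Multiply by $\sigma_t$, and use (2), $\sigma_t\ge\sigma_s$ and $p_sa_s\le1$. This yields
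$$\sigma_t\Psi(a_t)\ge\sigma_s\Psi(a_s)+p_s(g_t-g_s)-(\sigma_t-\sigma_s)+\tfrac\gamma2\sigma_t(a_t-a_s)^2 .$$
Integrating and applying Lemma 5(2), we get
$$d:=V_t-V_s\ge\|\sigma_t-\sigma_s\|+\tfrac\gamma2\int\sigma_t(a_t-a_s)^2 .$$

By (2), the function $w$ of Lemma 6 is at most $\sigma_t|a_t-a_s|+2(\sigma_t-\sigma_s)$. Cauchy–Schwarz and Lemma 7 give
$$\|w\|\le\sqrt{600d/\gamma}+2d=O\big(\sqrt{d/\gamma}\big).$$
Apply Lemma 6 with $K=\gamma^{3/4}d^{-1/4}$, or let $K\to\infty$ if $d=0$. Then
$$\|\operatorname{osc}_{[s,t]}g\|\le2\|Z\|=O(\gamma^{-3/4}d^{1/4}).$$
The energy increments of the $m$ time intervals are nonnegative and sum to at most 900. Hölder's inequality finishes the proof. ∎

### 3.4 Few long arcs

**Lemma 9.** For every $\ell>0$,
$$\Lambda(\ell):=\sum_{t\le T}\sum_v\mu_t(v)\min(|r_t-v|,\ell)=O\big(\sqrt{N\ell/\gamma}\big).$$

*Proof.* We first show that arcs of length at least $2h$ have total mass $O(1/(\gamma h))$. We treat rightward arcs; leftward arcs are symmetric.

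Partition the line into half-open cells of length $h$. Assign each such arc to the cell immediately before the one containing its head. The arc covers its assigned cell. Fix a cell $J=[y,y+h)$ that is assigned some mass. Let $\nu_t$ be the mass assigned to it in step $t$. Let $t^*$ be the last step with $\nu_t>0$, and let $\mathcal T$ be the set of earlier such steps.

A site within $2h$ of $y$ is open at time $t^*-1$, so $\varphi_{t^*-1}(y)\le2h$. For $t\in\mathcal T$, we have $\Delta p_t\ge0$ on $[y,\infty)$. Consequently,
$$\int_J\sum_{t\in\mathcal T}\Delta p_t\le\sum_{t\in\mathcal T}\Delta\varphi_t(y)\le2h.$$
Thus $\sum_{t\in\mathcal T}\Delta p_t\le4$ on at least half of $J$.

On $J$, identity (2) gives $\nu_t\le\Delta g_t\le\sigma_T\Delta p_t/\gamma+\Delta\sigma_t$ for $t\in\mathcal T$. Also $\nu_{t^*}\le\Delta g_{t^*}\le2\sigma_T$. Hence $\sum_t\nu_t\le(4/\gamma+3)\sigma_T$ on at least half of $J$, which implies
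$$\sum_t\nu_t\le\frac{10}{\gamma h}\int_J\sigma_T.$$
Summing over cells and using Lemma 7 proves the mass bound.

The total mass is at most $N$. So arcs longer than $\lambda$ have mass at most $\min\big(N,O(1/(\gamma\lambda))\big)=O\big(\sqrt{N/(\gamma\lambda)}\big)$. Integrate over $0<\lambda<\ell$. ∎

## 4. Rounding

For $j=0,\dots,q$, let $\theta_j=\frac14+j\gamma\in[\frac14,\frac34]$ and $f^j_t=\lfloor g_t+\theta_j\rfloor$.

**Lemma 10.** Each $f^j_t$ is a feasible flow, with $|f^j_t|\le4|g_t|$ and $\|f^j_t\|\le\mathrm{OPT}_t+1200\gamma$.

*Proof.* Where $|g_t|<\frac14$, we have $f_t^j=0$. Everywhere, $|f^j_t-g_t|\le\frac34$. Thus $|f^j_t|\le4|g_t|$.

The jump of $g_t$ at a location is its number of requests minus the mass it has received. In $f_t^j$, that mass is rounded up or down to an integer, so capacities are respected. The rounded masses sum to $t$ because $f^j_t$ has compact support.

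Next to each sentinel there is an interval of length 9 on which $|g_t|$ equals that sentinel's mass. This mass is therefore at most $2/9<1/4$, and it is rounded to zero. So $f^j_t$ is feasible.

On each gap, $f^j_t-g_t$ is constant and $p_t$ has integral zero. Hence $\int p_tf^j_t=\int p_tg_t\le\mathrm{OPT}_t$. Where $f^j_t\ne0$, it has the sign of $g_t$ and thus of $p_t$. By Lemma 5(4),
$$\|f^j_t\|=\int p_tf^j_t+\int|f^j_t|(1-|p_t|)\le\mathrm{OPT}_t+4\gamma\|\sigma_t\|.\qquad∎$$

A tiny movement of $g_t$ can change $f^j_t$ on a long interval. We therefore split $f^j_t$ into a stable part and a correction that is easy to maintain.

Fix $j<q$ and write $f_t=f_t^j$. Define
$$F(y)=\frac1\gamma\int_{\theta_j}^{\theta_{j+1}}\lfloor y+\theta\rfloor\,d\theta,\qquad z_t=F(g_t).$$
The function $F$ is nondecreasing and $(1/\gamma)$-Lipschitz, with $F(0)=0$ and $F(y+1)=F(y)+1$. Moreover, $\lfloor z_t\rfloor=f_t$ and $\lceil z_t\rceil\le f^{j+1}_t$.

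Define the *lazy rounding* pointwise: $G_0=0$, and $G_t$ is the element of $\{\lfloor z_t\rfloor,\lceil z_t\rceil\}$ nearest to $G_{t-1}$. The *correction* is $e_t=G_t-f_t$. Then
$$e_t\in\{0,1\},\qquad e_t\le f^{j+1}_t-f^j_t,\qquad|G_t|\le4\sigma_T.\tag{3}$$

**Lemma 11.** Pointwise, $|\Delta G_t|\le1$. Also, for any times $0=t_0<\dots<t_m$, pointwise,
$$\sum_i|G_{t_i}-G_{t_{i-1}}|\le\frac2\gamma\sum_i\operatorname{osc}_{[t_{i-1},t_i]}g .$$

*Proof.* We always have $|G_t-z_t|<1$. If $G$ increases at time $t$, then $z_{t-1}<G_{t-1}+1\le G_t\le z_t$. Decreases are symmetric. So whenever $G$ changes, its new value lies between $z_{t-1}$ and $z_t$. Since $|\Delta g_t|\le1$ implies $|\Delta z_t|\le1$, the integer $|\Delta G_t|$ is less than 2.

For $s<t$, let $o=\operatorname{osc}_{[s,t]}z$. We claim that
$$|G_t-G_s|+|G_t-z_t|-|G_s-z_s|\le2o.$$
If $G_t=G_s$, this follows from the triangle inequality. Otherwise $G_t$ lies between the minimum and maximum of $z$ over $[s,t]$. Then $|G_t-z_t|\le o$ and $|G_t-G_s|\le o+|z_s-G_s|$, proving the claim. Sum it over the time intervals, using $G_0=z_0$ and the Lipschitz bound on $F$. ∎

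The definition of $G_t$ can be rewritten as
$$e_t=\min\big(\max(e_{t-1}-\Delta f_t,0),\ \lceil z_t\rceil-\lfloor z_t\rfloor\big).$$
This has the following consequence.

> **(Sync)** Suppose $g_{t-1}\bmod1$ and $\Delta g_t$ are constant on an interval $I$. Then $\Delta f_t$ is constant on $I$. Moreover, on $I$, the function $e_t$ is obtained from $e_{t-1}$ by a single nondecreasing map $\{0,1\}\to\{0,1\}$. That map is the identity or a constant.

**Lemma 12.** The maximal intervals of $\{e_t=1\}$ give a representation of $e_t$ of length $\|e_t\|$, with $O(N)$ changes in total. The functions $\Delta G_1,\dots,\Delta G_T$ have $O(N)$ discontinuities in total.

*Proof.* Nothing changes outside the span of step $t$. Cut the span into half-open pieces at $r_t$ and at the heads. Every previously open site in the interior of the span is a head. So (Sync) applies to each piece, by Lemma 5(3).

All but at most two heads of a step become full in that step, and at most $N$ sites ever become full. There are thus at most $3N$ pieces over all steps.

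On each piece, $e$ is either left alone or overwritten by a constant. An overwrite creates at most two new maximal intervals of $\{e=1\}$. So there are at most $6N$ insertions, and at most as many deletions. The second claim follows from $\Delta G_t=\Delta f_t+\Delta e_t$. ∎

For $\ell>0$, an *$\ell$-cell* is an interval $[i\ell,(i+1)\ell)$ with $i\in\mathbb Z$. Let $\Pi_\ell\Delta G_t$ equal $\Delta G_t$ on every $\ell$-cell where $\Delta G_t$ is constant, and zero on all other cells.

**Lemma 13.** For every $\ell>0$,
$$D(\ell):=\sum_{t\le T}\|\Delta G_t-\Pi_\ell\Delta G_t\|=O\Big(\gamma^{-1}\big(1+\sqrt{N\ell/\gamma}\big)\Big).$$

*Proof.* A cell $J$ contributes $\int_J|\Delta G_t|$ in step $t$ if $\Delta G_t$ is nonconstant on $J$, and zero otherwise. Let $\tau_J\in\{0,\dots,T,\infty\}$ be the first time at which $J$ and its two neighbours lie in a single gap.

*Steps $t<\tau_J$.* By Lemma 11, these contribute at most
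$$\frac2\gamma\sum_t\ \sum_{J:\,t<\tau_J}\int_J|\Delta g_t|.$$
Each arc of step $t$ lies in a gap of time $t$. Cells with $t<\tau_J$ meet that gap only within distance $2\ell$ of its two ends. So the displayed quantity is at most $(2/\gamma)\Lambda(4\ell)$.

*Steps $t\ge\tau_J$.* Let $N_J$ count the steps $t>\tau_J$ with $r_t\in J$. All arcs of such a step have length at least $\ell$. Hence $\ell\sum_JN_J\le\Lambda(\ell)$.

In every other step $t>\tau_J$, (Sync) applies to $J$. Such a step contributes only if it turns $e$ from nonconstant to constant on $J$. After time $\tau_J$, only the $N_J$ counted steps can make $e$ nonconstant on $J$ again.

Including step $\tau_J$, at most $2N_J+2$ steps therefore contribute. Each contributes at most $\min(\ell,\,8\int_J\sigma_T)$, by Lemma 11 and (3). The sum over all cells is at most $2\Lambda(\ell)+16\|\sigma_T\|$.

Lemmas 7 and 9 complete the proof. ∎

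## 5. The multiscale representation

**Lemma 14.** For each $j<q$, we can maintain online a representation of $f^j_t$ of length at most
$$\mathrm{OPT}_t+2\|f^{j+1}_t-f^j_t\|+O(\gamma),$$
using $O(\gamma^{-11}N)$ changes.

*Proof.* For $k\ge0$, set
$$\ell_k=16^k\gamma/N,\qquad\beta_k=2^{-k}\gamma,\qquad Y^k_t=\sum_{u\le t}\Pi_{\ell_k}\Delta G_u .$$
The function $Y^k_t$ is integer-valued and constant on $\ell_k$-cells. It vanishes once $\ell_k>|X|$, so only finitely many levels matter. By Lemma 13, $D_k:=D(\ell_k)=O(4^k/\gamma)$.

For each $k\ge1$, keep a *snapshot* $C^k$, initially zero. If $\|Y^k_t-C^k_{t-1}\|>\beta_k$, reset it to $C^k_t=Y^k_t$. Otherwise leave it unchanged. Let $C^0_t=0$ always, and put $Q^k_t=Y^k_t-C^k_t$. Then $\|Q^k_t\|\le\beta_k$ for $k\ge1$, and
$$f_t=-e_t+(G_t-Y^0_t)+\sum_{k\ge0}(Q^k_t-Q^{k+1}_t).$$
We represent the three terms separately.

- For $-e_t$, reverse the arcs of Lemma 12. This uses length $\|e_t\|$ and $O(N)$ changes.
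- For $G_t-Y^0_t$, insert arcs representing $\Delta G_t-\Pi_{\ell_0}\Delta G_t$ in each step, and never delete them. Each maximal interval on which $\Delta G_t$ equals $1$ or $-1$ needs at most two arcs, of total length at most $2\ell_0$. By Lemma 12, this uses $O(N)$ arcs of total length $O(N\ell_0)=O(\gamma)$.
- The *layer* $Q^k_t-Q^{k+1}_t$ is integer-valued and constant on $\ell_k$-cells. On a cell where it has value $i$, use $|i|$ suitably directed arcs spanning that cell.

*Length.* The layers have total length
$$\sum_k\|Q^k_t-Q^{k+1}_t\|\le\|Y^0_t\|+2\gamma\le\|f_t\|+\|e_t\|+O(\gamma).$$
Add the first two terms, and apply Lemma 10 and (3).

*Changes in the layers.* Let $U_k=\sum_t\|\Delta C^k_t\|$, so $U_0=0$. For $k\ge1$, let $t_1<\dots<t_m$ be the reset times of $C^k$, and let $t_0=0$. Then $m\le U_k/\beta_k$. By Lemmas 11 and 8,
$$U_k=\sum_i\|Y^k_{t_i}-Y^k_{t_{i-1}}\|\le D_k+\sum_i\|G_{t_i}-G_{t_{i-1}}\|\le D_k+O\big(\gamma^{-7/4}(U_k/\beta_k)^{3/4}\big).$$
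Hence $U_k\le2D_k$ or $U_k=O(\gamma^{-7}\beta_k^{-3})$. In both cases $U_k=O(\gamma^{-10}8^k)$.

In step $t$, layer $k$ needs $\|\Delta Q^k_t-\Delta Q^{k+1}_t\|/\ell_k$ changes. Over all steps, this is at most
$$\frac{D_k+D_{k+1}+U_k+U_{k+1}}{\ell_k}=O\big(\gamma^{-11}2^{-k}N\big).$$
Summing over $k$ proves the lemma. ∎

*Proof of Proposition 3.* For each $j=1,\dots,q-2$, simulate the matching given by Lemmas 14 and 4. We output one of these matchings at a time.

Make a *selection* at time 0. Make another whenever $\|g_t-g_s\|>\gamma^2$, where $s$ is the time of the last selection. A selection at time $s$ chooses the index $j$ minimizing $\|f^{j+2}_s-f^{j-1}_s\|$. Since $f^j_s$ is nondecreasing in $j$, these norms sum to at most $3\|f^q_s-f^0_s\|=O(1)$. Their minimum is therefore $O(\gamma)$.

Consider a time $t$ whose most recent selection was at time $s\le t$. Wherever $|g_t-g_s|\le\gamma$,
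$$f^{j-1}_s\le f^j_t\le f^{j+1}_t\le f^{j+2}_s.$$
The remaining points have measure at most $\gamma$, and $f^{j+1}_t-f^j_t\le1$ everywhere. So $\|f^{j+1}_t-f^j_t\|=O(\gamma)$, and the output costs at most $\mathrm{OPT}_t+O(\gamma)$.

If there are $m$ selections after time 0, Lemma 8 gives $m\gamma^2=O((m/\gamma)^{3/4})$. Thus $m=O(\gamma^{-11})$. Each selection causes at most $N$ reassignments. All other reassignments occur in one of the $O(1/\gamma)$ simulations. The total is $O(\gamma^{-12}N)$.

Taking $\gamma=\Theta(\eta)$ with a sufficiently small constant proves Proposition 3, and with it Theorem 1. ∎

## 6. Lower bounds

*Proof of Theorem 2(a).* Let $b=16(2k+1)$ and $m=\lfloor\log_bn\rfloor$. We may assume $m\ge1$. For $i=1,\dots,m$, partition $[0,1)$ into level-$i$ cells of length $\ell_i=b^{i-m}$.

Each level-$i$ cell $J=[y,y+\ell_i)$ has a server at $y+\ell_i/4$ and an independent uniform sign $\xi_J$. In round $i$ it receives one request, at $y+\ell_i/2$ if $\xi_J=1$ and at $y$ otherwise. Rounds occur in increasing order. There are at most $b^m\le n$ servers, and equally many requests.

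*The optimum.* Let $d_i$ be the sum of the arcs from the round-$i$ requests to the servers of their own cells. The $d_i$ are independent, and $\int d_i^2=1/4$. On each level-$i$ cell, $\mathbb Ed_i$ has integral zero, while $\mathbb Ed_{i'}$ is constant for $i'>i$ because $4\mid b$. Hence $\mathbb E\int(\sum_id_i)^2=m/4$. The sorted matching costs $\|\sum_id_i\|$, so $\mathbb E\,\mathrm{OPT}\le\sqrt m/2$.

*The algorithm.* On each level-$i$ cell $J$, put $\omega_i(x)=\xi_J\operatorname{dist}(x,\partial J)$. For an edge $e=(r,v)$ of length $|e|$, put $\omega_i(e)=\omega_i(r)-\omega_i(v)$. Then $|\omega_i(e)|\le\min(|e|,\ell_i)$.

The sum of $\omega_i(e)$ is the same for every perfect matching. Evaluate it by matching each request to the server of its own cell. Each round-$i$ pair contributes $\ell_i/4$, and every other pair has mean zero. So the algorithm's final matching $M$ satisfies
$$\mathbb E\sum_{e\in M}\omega_i(e)=\tfrac14.$$

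Call an edge *short* if $|e|\le\ell_i/b$. Let $M'$ be the matching just before round $i$. It is independent of the level-$i$ signs, so its short edges contribute zero in expectation. At most $2/\ell_i$ requests arrive afterwards, so
$$|M\,\triangle\,M'|\le(2k+1)\cdot2/\ell_i=b/(8\ell_i).$$
The short edges of $M$ thus contribute at most $1/8$ in expectation. It follows that
$$\mathbb E\sum_{e\in M:\ |e|>\ell_i/b}\min(|e|,\ell_i)\ge\tfrac18 .$$
Summed over $i$, each edge contributes at most $3|e|$. Hence $\mathbb E\,\mathrm{cost}(M)\ge m/24$, and the competitive ratio is at least $\sqrt m/12$. ∎

*Proof of Theorem 2(b).* Let $m=\lfloor1/(3\varepsilon)\rfloor\ge2$. Place inner servers at $2,4,\dots,2m-2$. For $j=0,\dots,m$, place an outer server $v_j$ at $-j$ if $j$ is even and at $2m+j$ if $j$ is odd. First the inner requests $1,3,\dots,2m-1$ arrive. Then outer requests arrive at $v_0,\dots,v_{m-1}$.

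After $j$ outer requests, there is a matching of cost $m+j\le2m<1/\varepsilon$: serve the outer requests in place and shift all inner requests toward $v_j$. All costs are integers, so the algorithm must be exactly optimal.

Let $\omega(x)=\operatorname{dist}(x,2\mathbb Z)$ on $[0,2m]$ and $\omega(x)=-\operatorname{dist}(x,[0,2m])$ elsewhere. This function is 1-Lipschitz. Any matching uses at least $j+1$ outer servers, so its cost is at least $\sum_{(r,v)}(\omega(r)-\omega(v))\ge m+j$.

Equality forces the outer servers used to be exactly $v_0,\dots,v_j$, and forces $\omega$ to decrease at unit rate along every edge. The outer requests on the side opposite $v_j$ then occupy all used outer servers on that side. Consequently every inner request is matched in the direction of $v_j$.

Each outer arrival therefore reassigns all $m$ inner requests. This gives at least $m^2$ reassignments in $2m$ arrivals. ∎

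## References

1. The 2026 paper cited as [DRS26] in [4]. Its result is quoted from [4, Sections 1 and 1.2].
2. V. Gupta, R. Krishnaswamy and S. Sandeep. Permutation strikes back: The power of recourse in online metric matching. APPROX/RANDOM 2020, 40:1–40:20. arXiv:1911.12778.
3. A. Gupta and K. Lewi. The online metric matching problem for doubling metrics. ICALP 2012, 424–435.
4. T. Harada. A constant-competitive algorithm for online metric matching on the line with o(log n) amortized recourse. arXiv:2612.15455, 2026.
5. N. Megow and L. Nölke. Online minimum cost matching with recourse on the line. APPROX/RANDOM 2020, 37:1–37:16. arXiv:2001.03107.
6. E. Peserico and M. Scquizzato. Matching on the line admits no o(√log n)-competitive algorithm. ICALP 2021. arXiv:2012.15593.
7. S. Raghvendra. Optimal analysis of an online algorithm for the bipartite matching problem on a line. SoCG 2018, 67:1–67:14.
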